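\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}[section]
\newtheorem*{MLem}{Main Lemma}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fJ}{\mathfrak J}

\begin{document}

\title{\normalsize\bf Birch's theorem for forms of differing degrees\\
and the cost of equations of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

By a classical theorem of Birch \cite{Bir}, the common integer zeros of $R$ forms
$F_1,\dots,F_R\in\Z[x_1,\dots,x_n]$ of the same degree $D\ge2$ obey the Hardy--Littlewood formula
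\begin{equation}\label{HL}
N(P)=\sum_{\substack{x\in\Z^n\\ F_1(x)=\dots=F_R(x)=0}}w(x/P)
=\fS\,\fJ\,P^{n-\cD}+O(P^{n-\cD-\delta})
\end{equation}
with some $\delta>0$, as soon as
\begin{equation}\label{Birch}
n-B>R(R+1)(D-1)2^{D-1}.
\end{equation}
Here $w$ is a weight, $\cD$ is the sum of the degrees, $\fS$ and $\fJ$ are the singular series and integral, and $B$ is the dimension of a singular locus. In this paper we extend the theorem to forms of unequal degrees without any loss in \eqref{Birch}. We also show that equations of low degree can be added to a system at almost no cost.

For equal degrees \eqref{Birch} has been sharpened several times. Browning and Prendiville \cite{BP} improved it for $R=1$. Rydin Myerson \cite{RM1,RM2} obtained bounds linear in $R$ for quadratic forms and for generic forms of higher degree.

Unequal degrees were treated by Schmidt \cite{Sch} in 1985, with a much larger number of variables. In 2017 Browning and Heath-Brown \cite{BH} adapted Birch's own method to this case; see \cite{FM} for number fields. For a non-singular pair of forms of degrees $D>E\ge2$ their condition is
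\begin{equation}\label{BHpair}
n>(E+2)(D-1)2^{D-1}+E2^{E-1}.
\end{equation}
For $r$ forms of degree $D$, together with forms of lower degree whose degrees add up to $\cE$, it requires at least
\begin{equation}\label{BHlow}
n>r(r+1+\cE)(D-1)2^{D-1}.
\end{equation}
Better results are known for special systems, such as a cubic and a quadric \cite{BDH}, or a diagonal form on a hypersurface of lower degree \cite{BrP,TJ}. To our knowledge \eqref{BHpair} and \eqref{BHlow} have not been improved for general forms of large degree.

These bounds leave two problems. First, as is observed in \cite{BH}, for $E\ge4$ a pair of degrees $D,E$ needs more variables than a pair of degrees $D,D$, although it ought to be easier. When $E$ is close to $D$ the loss is a factor of about $D/6$. Secondly, in \eqref{BHlow} with $r=1$ every additional quadric costs $(D-1)2^D$ variables, as many as the form of degree $D$ itself.

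The first loss arises as follows. Browning and Heath-Brown treat the degrees in decreasing order. Suppose that the exponential sum with phase $\sum\alpha_iF_i$ is large, and that the $\alpha_i$ belonging to degrees above $d$ are near fractions with denominator $q$. They remove these forms by one differencing step along multiples of $q$. This is possible only for $q<P$, whereas information about the forms of degree $d$ would be useful up to $q\approx P^d$.

We will show that the denominators which occur have only small prime factors. Hence $q$ splits into $d$ factors of nearly equal size, and these can be used in $d$ separate steps. The splitting of a modulus between differencing steps comes from the $q$-analogue of van der Corput's method of Heath-Brown \cite{HB} and Graham--Ringrose \cite{GR}. Combined with the descent of \cite{BH}, it gives \eqref{HL} whenever
\[
n-B>(R+1)2^{D-1}\sum_{i=1}^R(\deg F_i-1).
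\]

For the second problem we perform the first differencing steps inside the variety defined by the forms of low degree. A polynomial of degree $e$ vanishes at all $2^k$ vertices of a parallelepiped once it vanishes at $\sum_{j\le e}\binom kj$ suitable ones. This replaces $\cE$ in \eqref{BHlow} by an exponentially small quantity. Parallelepipeds in varieties of high rank were used over finite fields by Kazhdan and Ziegler \cite{KZ}, for a different purpose.

\section{Statement of results}

Let $F_1,\dots,F_R$ be integral forms in $n$ variables, of degrees $d_i\ge2$. Put $D=\max d_i$ and $\cD=\sum d_i$. If there are $r_d\ge1$ forms of degree $d$, let
\begin{equation}
B_d=\dim\bigl\{x\in\mathbb C^n:\ \operatorname{rank}(\nabla F_i(x))_{d_i=d}<r_d\bigr\},
\qquad B=\max_d B_d .
\end{equation}
A common zero is non-singular if the Jacobian matrix has rank $R$ there. The system is non-singular if all its non-zero complex zeros are.

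\begin{Def}
A system is \emph{locally soluble} if it has a non-singular zero over $\R$ and over every $\Q_p$. It \emph{satisfies the Hardy--Littlewood formula} if \eqref{HL} holds for every smooth compactly supported $w$, where $\fS>0$, and where $\fJ>0$ whenever $w\ge0$ is positive at some non-singular real zero.
\end{Def}

\begin{Thm}\label{t1}
A locally soluble system satisfies the Hardy--Littlewood formula if
\begin{equation}\label{cond1}
n-B>(R+1)(\cD-R)2^{D-1}.
\end{equation}
In particular, Birch's condition \eqref{Birch} is sufficient for any $R$ forms of degrees between $2$ and $D$.
\end{Thm}

For the second theorem we write the system as $F_1,\dots,F_r$, $G_1,\dots,G_s$ with $r,s\ge1$. The $F_i$ have degree $D$, and $G_i$ has degree $e_i$ with $2\le e_i<D$. Put $E=\max e_i$ and $\cE=\sum e_i$. For an integer $k$ with $1\le k\le D-E$ let
\begin{equation}\label{lam}
\lambda=2^{-k}\sum_{i=1}^s e_i\sum_{j=0}^{e_i}\binom kj,
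\qquad m=\sum_{i=1}^s\binom{k-1}{e_i}.
\end{equation}

\begin{Thm}\label{t2}
Such a system, if locally soluble, satisfies the Hardy--Littlewood formula provided that
\begin{align}
n-B&>r(r+1+2\lambda)(D-1)2^{D-1},\label{cond2}\\
n-B&\ge2^{E-1}\max\bigl(Em(m+1),\ 4\cE(\cE+r+2)\bigr).\label{cond3}
\end{align}
In $\fS$ and $\fJ$ the coordinates belonging to the $G_i$ are summed, respectively integrated, first.
\end{Thm}

The theorems have the following consequences.

\begin{Cor}\label{c1}
A non-singular system satisfies the Hasse principle if $n\ge(R+1)(\cD-R)2^{D-1}+R$. For a pair of degrees $D>E\ge2$ this reads
\[
n\ge3(D+E-2)2^{D-1}+2 .
\]
\end{Cor}

This improves \eqref{BHpair} for every pair with $D\ge4$. For example, a quintic and a quartic need $338$ variables in place of $417$.

\begin{Cor}\label{c2}
A locally soluble system of one form of degree $D\ge3$ and $s\ge1$ quadratic forms satisfies the Hardy--Littlewood formula if
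\[
n-B>\max\bigl((D-1)2^D+4sD^3,\ s^2D^4\bigr).
\]
\end{Cor}

\begin{Cor}\label{c3}
Let $D$ exceed a suitable absolute constant. A locally soluble system of $r$ forms of degree $D$ and at most $2^{D/200}$ forms of degrees between $2$ and $D/6$ satisfies the Hardy--Littlewood formula if
\[
n-B>\bigl(1+2^{-D/400}\bigr)\,r(r+1)(D-1)2^{D-1}.
\]
\end{Cor}

Thus exponentially many further equations leave Birch's bound for the forms of degree $D$ asymptotically unchanged.

\begin{Rem}
We gain nothing for equal degrees, or for one cubic and one quadric, and \eqref{cond1} remains quadratic in $R$. For some systems with many forms of low degree the condition of \cite{BH} is weaker than \eqref{cond1}.
\end{Rem}

\section{Notation}

We write $e(t)=e^{2\pi it}$, $|x|$ for the maximum norm, and $\|\xi\|$ for the distance in this norm from $\xi$ to the nearest integer vector. An integer is $Y$-smooth if it has no prime factor above $Y$. All constants may depend on the forms and on $w$. After rescaling $P$ we may suppose that $w$ is real and supported in $|u|<1/2$. We always have $n>B$. Let
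\[
\Delta_hf(x)=f(x+h)-f(x),\qquad \partial_hg(x)=g(x+h)\overline{g(x)}.
\]

For $\alpha\in(\R/\Z)^R$, for $a\in(\Q/\Z)^R$ with least common denominator $q$, and for $\theta\in\R^R$ put
\begin{gather*}
S(\alpha)=P^{-n}\sum_{x\in\Z^n}w(x/P)\,e\Bigl(\sum_i\alpha_iF_i(x)\Bigr),\\
S_a=q^{-n}\sum_{x\bmod q}e\Bigl(\sum_ia_iF_i(x)\Bigr),\qquad
I(\theta)=\int w(u)\,e\Bigl(\sum_i\theta_iF_i(u)\Bigr)du.
\end{gather*}
Then $N(P)=P^n\int S(\alpha)\,d\alpha$, $\fS=\sum_aS_a$ and $\fJ=\int I(\theta)\,d\theta$.

We call $H(a,\theta)=q\max(1,|\theta|)$ the height of $(a,\theta)$. The major arcs $\fM(Q)$ consist of the $\alpha$ with $\|q\alpha_i\|\le QP^{-d_i}$ for some positive integer $q\le Q$ and all $i$. Equivalently,
\begin{equation}\label{rep}
\alpha_i=a_i+\theta_iP^{-d_i}\quad(1\le i\le R),\qquad H(a,\theta)\le Q.
\end{equation}
Since $d_i\ge2$, this representation is unique if $2Q^2<P^2$. Further,
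\begin{equation}\label{meas}
\sum_a\operatorname{meas}\{\theta:H(a,\theta)\le Q\}\ll Q^{R+1},\qquad
\operatorname{meas}\fM(Q)\ll Q^{R+1}P^{-\cD}.
\end{equation}
The same statements apply to any subsystem.

If $d_i=d$, then $\Gamma_i(z_1,\dots,z_d)=\Delta_{z_1}\cdots\Delta_{z_d}F_i$ is a symmetric multilinear form with integer coefficients. For $z=(z_1,\dots,z_{d-1})$ let $M_d(z)$ be the $r_d\times n$ matrix whose rows are the coefficient vectors of the linear forms $\Gamma_i(z,\cdot)$ with $d_i=d$.

\section{Auxiliary results}

We begin with van der Corput's inequality.

\begin{Lem}\label{vdc}
Let $g:\Z^n\to\mathbb C$ be supported in $|x|\le P$, let $q$ be a positive integer and let $1\le Z\le P/q$. Then
\[
\Bigl|P^{-n}\sum_xg(x)\Bigr|^2\ll Z^{-n}\sum_{|z|<Z}\Bigl|P^{-n}\sum_x\partial_{qz}g(x)\Bigr|.
\]
\end{Lem}

This follows by averaging over the shifts $qz$ with $0\le z_j<Z$ and applying the Cauchy--Schwarz inequality.

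\begin{Lem}\label{lin}
Let $X,Z\ge1$.

{\rm(i)} If $W$ is smooth and supported in $|u|\le1$, and its derivatives of each fixed order are $O(1)$, then
\[
X^{-n}\sum_{y\in\Z^n}W(y/X)e(\xi\cdot y)\ll(1+X\|\xi\|)^{-n-1}.
\]

{\rm(ii)} Uniformly for linear maps $\Lambda:\R^n\to\R^n$ and $\zeta\in\R^n$,
\[
\sum_{|z|<Z}(1+X\|\Lambda z+\zeta\|)^{-n-1}\ll\#\{|z|<Z:\ \|\Lambda z\|<1/X\}.
\]
\end{Lem}

\begin{proof}
Part (i) is Poisson summation. For (ii), divide the torus into cubes of side $1/\lceil2X\rceil$. Classify the $z$ by their orthant and by the cube containing $\Lambda z+\zeta$. The difference of two members of a class is counted on the right, so this count bounds the size of each class. The maxima of the summand over the cubes have sum $O(1)$.
\end{proof}

\begin{Lem}\label{shrink}
Let $\Lambda$ be a real symmetric $n\times n$ matrix, $Z>1$, $0<\eta\le1/Z$ and $0<t\le1$. Then
\[
\#\{|z|<Z:\|\Lambda z\|<\eta\}\ll_n t^{-n}\,\#\{|z|<tZ:\|\Lambda z\|<t\eta\}.
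\]
\end{Lem}

This is Davenport's shrinking lemma \cite[Lemma 12.6]{Dav}.

The rational case of the next lemma is due to Birch \cite[\S3]{Bir}.

\begin{Lem}\label{rank}
Let $K\ge1$. The number of integral $z$ with $|z|<K$ and $\operatorname{rank}M_d(z)<r_d$ is $O(K^{(d-2)n+B})$. The same bound holds for the rank modulo $p$, uniformly for primes $p\ge\max(2K,p_0)$, where $p_0$ depends only on the forms.
\end{Lem}

\begin{proof}
The rank condition defines a cone $V$ in affine $(d-1)n$-space. On the diagonal $z_1=\dots=z_{d-1}=x$, which has codimension $(d-2)n$, the rows of $M_d$ are $(d-1)!\,\nabla F_i(x)$. Hence $\dim V\le(d-2)n+B$. The reduction of $V$ modulo $p$ has the same dimension for all large $p$.

Over any algebraically closed field, a variety of dimension $b$ and bounded degree has $O(|A|^b)$ points with coordinates in a finite set $A$. Indeed, on each component of positive dimension some coordinate is non-constant. We fix its value in $|A|$ ways, and use B\'ezout's theorem and induction on $b$. We apply this to the integers of absolute value less than $K$, which are distinct modulo $p$.
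\end{proof}

\begin{Lem}\label{poisson}
If $\alpha$ is given by \eqref{rep} with $H(a,\theta)\le P^{3/4}$, then $S(\alpha)=S_aI(\theta)+O_A(P^{-A})$ for every $A>0$.
\end{Lem}

\begin{proof}
Apply Poisson summation in each residue class modulo $q$. The zero frequency gives $S_aI(\theta)$. By repeated integration by parts a frequency $\ell\ne0$ gives $O_A\bigl((H(a,\theta)/P|\ell|)^A\bigr)$.
\end{proof}

\section{Main Lemma. Smooth denominators}

In this section we fix a degree $d$ and write $r=r_d$, $M=M_d$. For $\beta\in\R^r$ let
\begin{equation}
\nu(\beta;Z_1,\dots,Z_d)=
\frac{\#\{z:\ |z_l|<Z_l\ (l<d),\ \|\beta M(z)\|<1/Z_d\}}{(Z_1\cdots Z_{d-1})^n}.
\end{equation}
The first assertion of the following lemma is Birch's argument, with unequal ranges. The second is the additional information that we need.

\begin{Lem}\label{dio}
There is a constant $C_0$ with the following property. Let $1\le Y\le Z_l\le Z_d$ for all $l$, put $Z=Z_1\cdots Z_d$, and suppose that
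\[
\nu(\beta;Z_1,\dots,Z_d)\ge C_0Y^{-(n-B)}.
\]
Then there is a positive integer $q'$ with
\[
q'\le Y^{r(d-1)},\qquad \|q'\beta\|\le Y^{r(d-1)}/Z .
\]
If $Y^{(r+1)(d-1)}\le Z$, then $q'$ can be chosen $Y$-smooth.
\end{Lem}

\begin{proof}
Let $K=Y/C_1$, where $C_1\ge\max(2,p_0)$ is a large constant and $C_0$ is large in terms of $C_1$. Since $\nu\ll1$, the hypothesis forces $K\ge2$.

When all the vectors but $z_l$ are fixed, the map $z_l\mapsto\beta M(z)$ has a symmetric matrix. We apply Lemma~\ref{shrink} to each $z_l$ in turn, with $t=K/Z_l$. This gives $\nu\ll K^{-(d-1)n}\#\mathcal Z$, where
\[
\mathcal Z=\{z:\ |z|<K,\ \|\beta M(z)\|<K^{d-1}/Z\}.
\]
For large $C_0$ the size of $\mathcal Z$ therefore exceeds the bound of Lemma~\ref{rank}. So $\mathcal Z$ contains a $z$ with $\operatorname{rank}M(z)=r$. Moreover, for each prime $p>Y$ it contains a $z$ for which $M(z)$ has rank $r$ modulo $p$.

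Take a non-zero $r\times r$ minor $\Delta$ of some $M(z)$ with $z\in\mathcal Z$. The entries are $O(K^{d-1})$, so Cramer's rule gives $b\in\Z^r$ with
\begin{equation}\label{cramer}
\Delta\ll K^{r(d-1)},\qquad |\Delta\beta-b|\ll K^{r(d-1)}/Z .
\end{equation}
Write $b/\Delta=b'/q'$, where $q'\ge1$ and $\gcd(q',b'_1,\dots,b'_r)=1$. For large $C_1$ this $q'$ satisfies the first assertion.

Now let $v$ be any column of $M(z)$, for any $z\in\mathcal Z$, and let $\ell$ be an integer nearest to $\beta\cdot v$. By \eqref{cramer},
\[
|b\cdot v-\Delta\ell|\le|(b-\Delta\beta)\cdot v|+|\Delta|\,|\beta\cdot v-\ell|
\ll K^{(r+1)(d-1)}/Z .
\]
If $Y^{(r+1)(d-1)}\le Z$ and $C_1$ is large, the integer on the left is zero. Hence $q'\mid b'\cdot v$. If a prime $p$ divides $q'$, then $b'\not\equiv0\pmod p$, while $b'M(z)\equiv0\pmod p$ for every $z\in\mathcal Z$. We have seen that this is impossible for $p>Y$.
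\end{proof}

\begin{MLem}
There is a constant $C$ with the following property. Let $Y\ge1$, let $q\le Q$ be a positive integer, and suppose that
\[
\|q\alpha_i\|\le QP^{-d_i}\quad(d_i>d),\qquad |S(\alpha)|\ge CY^{-(n-B)/2^{d-1}}.
\]
Suppose also that one of the following holds:

{\rm(a)} $QY\le P$;

{\rm(b)} $q$ is $Y$-smooth and $QY^{2d-1}\le P^d$.

\noindent Then there is a positive integer $q'\le Y^{r(d-1)}$ with
\[
\|qq'\alpha_i\|\le QY^{r(d-1)}P^{-d_i}\qquad(d_i\ge d).
\]
If $QY^{(r+1)(d-1)}\le P^d$, then $q'$ can be chosen $Y$-smooth.
\end{MLem}

\begin{proof}
We first find positive integers $q_l$ and real numbers $Q_l$ with
\begin{equation}\label{split}
q=q_1\cdots q_d,\qquad Q=Q_1\cdots Q_d,\qquad q_l\le Q_l\le P/Y .
\end{equation}
In case (a) take $q_1=q$, $Q_1=Q$, and all other factors equal to $1$.

In case (b) distribute the prime factors of $q$ one at a time, each to a currently smallest $q_l$. Then $\max q_l\le Y\min q_l$ throughout, and so
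\[
(\max q_l)^d\le qY^{d-1}\le(P/Y)^d .
\]
Since $q\le Q\le(P/Y)^d$, we can increase the $Q_l$ from $q_l$ towards $P/Y$ until their product is $Q$.

Put $Z_l=P/Q_l\ge Y$, and number the factors so that $Z_d$ is largest. Let $g(x)$ be the summand in $S(\alpha)$, and let $h_l=q_lz_l$. Repeated use of Lemma~\ref{vdc} and the Cauchy--Schwarz inequality gives
\begin{equation}\label{weyl}
|S(\alpha)|^{2^{d-1}}\ll(Z_1\cdots Z_{d-1})^{-n}
\sum_{\substack{|z_l|<Z_l\\ l<d}}
\Bigl|P^{-n}\sum_x\partial_{h_1}\cdots\partial_{h_{d-1}}g(x)\Bigr|.
\end{equation}
In the inner sum we replace $x$ by $x+h_d$, where $h_d=q_dy$, and average over $y\in\Z^n$ with the weight $\psi(y/Z_d)$. Here $\psi\ge0$ is a fixed smooth function, supported in $|u|\le1$ and positive at $0$.

Fix $z$ and $x$; we may suppose $|x|\le2P$. Up to a constant, the phase as a function of $y$ is
\[
\sum_i\alpha_i\,\Delta_{h_1}\cdots\Delta_{h_d}F_i(x).
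\]
The forms of degree less than $d$ contribute nothing. Those of degree $d$ contribute $\beta M(z)\cdot y$, where $\beta=(q\alpha_i)_{d_i=d}$.

If $d_i>d$, then $\Delta_{h_1}\cdots\Delta_{h_d}F_i(x)$ is an integral form of degree $d_i$ in $x,h_1,\dots,h_d$. Each of its monomials contains a coordinate of every $h_l$. Its values are therefore divisible by $q$, and as a polynomial in $y/Z_d$ it has coefficients
\[
\ll P^{d_i-d}\prod_{l\le d}q_lZ_l=qP^{d_i}/Q .
\]
But $\alpha_i$ is within $Q/(qP^{d_i})$ of a multiple of $1/q$. Modulo $1$, these forms thus contribute a polynomial in $y/Z_d$ with bounded coefficients.

As $q_dZ_d\le P$, the factors coming from $w$ also have bounded derivatives in $y/Z_d$. By Lemma~\ref{lin}(i) the average over $y$ is $O\bigl((1+Z_d\|\beta M(z)\|)^{-n-1}\bigr)$. We insert this in \eqref{weyl} and apply Lemma~\ref{lin}(ii) to $z_1$, obtaining
\[
|S(\alpha)|^{2^{d-1}}\ll\nu(\beta;Z_1,\dots,Z_d).
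\]
Since $Z_1\cdots Z_d=P^d/Q$, Lemma~\ref{dio} provides $q'$ and the required inequality for $d_i=d$. For $d_i>d$ we use $\|qq'\alpha_i\|\le q'\|q\alpha_i\|$.
\end{proof}

\section{Proof of Theorem 1}

Put
\[
\kappa=(n-B)/2^{D-1},\qquad u=(R+1)(\cD-R),
\]
so that $\kappa>u$. We claim that for every $Y\ge1$
\begin{equation}\label{level}
\operatorname{meas}\{\alpha:\ |S(\alpha)|\ge CY^{-\kappa}\}\ll Y^uP^{-\cD}.
\end{equation}

Take an $\alpha$ in this set and go through the degrees in decreasing order. At the degree $d$, let $j$, $r$ and $v$ be the numbers of forms with $d_i>d$, $d_i=d$ and $d_i<d$. Put
\[
\sigma=\sum_{d_i>d}(d_i-1),\qquad\tau=\sum_{d_i\le d}(d_i-1),\qquad\rho=j+r+1 .
\]
Suppose that we have found a $Y$-smooth $q$ with
\begin{equation}\label{ind}
q\le Y^\sigma,\qquad\|q\alpha_i\|\le Y^\sigma P^{-d_i}\quad(d_i>d).
\end{equation}
For $d=D$ we take $q=1$.

If
\begin{equation}\label{go}
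Y^{\sigma+\rho(d-1)}\le P^d,
\end{equation}
then the Main Lemma applies with $Q=Y^\sigma$. Indeed, for $j=0$ we have $Y\le P$, which is (a). For $j\ge1$ we have $\rho(d-1)\ge3(d-1)\ge2d-1$, which gives (b). Since $\rho\ge r+1$, the new factor $q'$ is $Y$-smooth. So \eqref{ind} holds at the next degree.

If \eqref{go} holds for every $d$, we arrive at $\alpha\in\fM(Y^{\cD-R})$, and \eqref{level} follows from \eqref{meas}.

Otherwise let $d$ be the largest degree for which \eqref{go} fails; it does not depend on $\alpha$. We use \eqref{ind} and \eqref{meas} for the $j$ coordinates with $d_i>d$, and estimate the other coordinates trivially. The measure in \eqref{level} is then
\[
\ll P^{-\cD}\,Y^{(j+1)\sigma}\prod_{d_i\le d}P^{d_i}.
\]
By the failure of \eqref{go}, the product is at most $Y$ to the power
\[
\sum_{d_i\le d}\frac{d_i}{d}\bigl(\sigma+\rho(d-1)\bigr)
=(r+v)\sigma+\rho\tau+(\rho-\sigma)\sum_{d_i<d}\Bigl(1-\frac{d_i}{d}\Bigr).
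\]
If $v\ge1$, then $\rho-\sigma\le r+1\le\tau$, because $\sigma\ge j$. The last term is therefore at most $v\tau$ in every case. Since $j+1+r+v=\rho+v=R+1$, the total exponent of $Y$ is at most $(R+1)(\sigma+\tau)=u$. This proves \eqref{level}.

Integrating \eqref{level} over the levels, we get
\begin{equation}\label{L1}
\int_{|S(\alpha)|\le\eta}|S(\alpha)|\,d\alpha\ll\eta^{1-u/\kappa}P^{-\cD},
\qquad\int|S(\alpha)|\,d\alpha\ll P^{-\cD}.
\end{equation}
These estimates do not require local solubility.

For $Y=P^{1/(2u)}$ all the conditions \eqref{go} hold. Hence $S(\alpha)\ll P^{-\kappa/(2u)}$ outside $\fM(P^{3/4})$. By \eqref{L1} this part of the torus contributes $O(P^{-\cD-\delta})$ to $\int S$.

To complete the series and the integral we use a device of Birch. Fix $(a,\theta)$ of height $H\ge2$, define $\alpha$ as in \eqref{rep} and $Y$ by $Y^{\cD-R}=H/2$, and let $P\to\infty$. For large $P$ the conditions \eqref{go} hold, and $\alpha\notin\fM(H/2)$ by the uniqueness in \eqref{rep}. So $|S(\alpha)|<CY^{-\kappa}$, and Lemma~\ref{poisson} gives
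\begin{equation}\label{decay}
S_aI(\theta)\ll H(a,\theta)^{-\kappa/(\cD-R)},\qquad\frac{\kappa}{\cD-R}>R+1 .
\end{equation}
Now Lemma~\ref{poisson}, \eqref{meas} and \eqref{decay} show that $\fM(P^{3/4})$ contributes $P^{-\cD}(\fS\fJ+O(P^{-\delta}))$. This is \eqref{HL}.

Taking $a=0$ in \eqref{decay}, we see that $\fJ$ converges absolutely. Taking $\theta=0$ and a weight with $\int w\ne0$, we see that $\fS$ does. Their positivity follows from local solubility in the classical way \cite[\S\S6--7]{Bir}; the argument is recalled at the end of Section~\ref{s8}. This proves Theorem~\ref{t1}.

\section{Minor arcs. Differencing inside a variety}

From now on we assume the hypotheses of Theorem~\ref{t2}. We write $S(\alpha,\beta)$, $S_{a,b}$ and $I(\theta,\phi)$, where the first argument belongs to $F=(F_1,\dots,F_r)$ and the second to $G=(G_1,\dots,G_s)$. The major arcs for $F$ alone will be denoted by $\fN(Q)$. Let
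\[
g(x)=1_{G(x)=0}\,w(x/P)\,e(\alpha\cdot F(x)),
\]
\begin{equation}\label{T}
T(\alpha)=P^{\cE-n}\sum_xg(x)=P^{\cE}\int S(\alpha,\beta)\,d\beta .
\end{equation}
Then $N(P)=P^{n-\cE}\int T(\alpha)\,d\alpha$.

We first count the possible edges of parallelepipeds on which $G$ vanishes.

\begin{Lem}\label{edges}
Let $0\le j\le k-1$ and $\mu_j=\sum_ie_i\binom j{e_i}$. The number of $(h_1,\dots,h_j)$ for which $\partial_{h_1}\cdots\partial_{h_j}g$ is not identically zero is $O(P^{jn-\mu_j})$.
\end{Lem}

\begin{proof}
For such a tuple $|h_l|<P$, and $G$ vanishes at all the vertices of some parallelepiped with edges $h_l$. Taking alternating sums over faces, we get
\[
\Phi_{i,U}(h):=\Bigl(\prod_{l\in U}\Delta_{h_l}\Bigr)G_i=0
\qquad\bigl(U\subset\{1,\dots,j\},\ |U|=e_i\bigr).
\]
The $\Phi_{i,U}$ are at most $m$ forms in $jn$ variables. Their degrees lie between $2$ and $E$ and have sum $\mu_j$. If there are none, the lemma is trivial.

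Consider a non-trivial complex combination $\Phi=\sum c_{i,U}\Phi_{i,U}$ of those of one degree $d$. Choose $U$ with $(c_{i,U})_i\ne0$. On the $n$-dimensional subspace given by $h_l=x$ for $l\in U$ and $h_l=0$ otherwise, we have $\Phi=d!\sum_ic_{i,U}G_i(x)$. So the cone $\nabla\Phi=0$ meets this subspace in dimension at most $B$, and has codimension at least $n-B$.

The coefficient vectors form a projective space of dimension at most $m-1$. Hence each singular locus of the system $(\Phi_{i,U})$ has codimension at least $n-B-m+1$. By \eqref{cond3} this exceeds $m(m+1)(E-1)2^{E-1}$. Thus the system satisfies \eqref{cond1}. The lemma follows from the second estimate in \eqref{L1}, used with a weight that majorizes the indicator of the unit cube.
\end{proof}

\begin{Lem}\label{minor}
Let $\omega=(n-B)/\bigl(r(D-1)2^{D-1}\bigr)$. If $1\le Q\le P^{r(D-1)}$ and $\alpha\notin\fN(Q)$, then
\[
T(\alpha)\ll P^\lambda Q^{-\omega}.
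\]
\end{Lem}

\begin{proof}
Put
\[
\Sigma_j=P^{-(j+1)n}\sum_{h_1,\dots,h_j}\Bigl|\sum_x\partial_{h_1}\cdots\partial_{h_j}g(x)\Bigr|,
\qquad L_j=\sum_ie_i\sum_{l=0}^{e_i}\binom jl .
\]
Then $|T(\alpha)|=P^{L_0}\Sigma_0$ and $L_k=2^k\lambda$. Pascal's rule gives $L_{j+1}=2L_j-\mu_j$.

We apply the Cauchy--Schwarz inequality only over the tuples counted in Lemma~\ref{edges}. For $j<k$ this gives $\Sigma_j^2\ll P^{-\mu_j}\Sigma_{j+1}$, that is, $(P^{L_j}\Sigma_j)^2\ll P^{L_{j+1}}\Sigma_{j+1}$. Therefore
\begin{equation}\label{first}
|T(\alpha)|^{2^k}\ll P^{2^k\lambda}\Sigma_k .
\end{equation}

Next we detect the equations $G=0$ at the $2^k$ vertices by integrals over $\beta_U\in(\R/\Z)^s$, $U\subset\{1,\dots,k\}$, and move the integrals outside. For some choice of the $\beta_U$, independent of $h$, we obtain
\[
\Sigma_k\le P^{-kn}\sum_{|h|<P}\Bigl|P^{-n}\sum_xW_h(x/P)\,
e\bigl(\alpha\cdot\Delta_{h_1}\cdots\Delta_{h_k}F(x)+\Psi_h(x)\bigr)\Bigr|.
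\]
Here $W_h$ is a product of translates of $w$, and
\[
\Psi_h(x)=\sum_U\beta_U\cdot G\Bigl(x+\sum_{l\in U}h_l\Bigr).
\]
The polynomial $\Psi_h$ has degree at most $E$, and its part of degree $E$ does not depend on $h$.

We apply Lemma~\ref{vdc} a further $D-1-k$ times, with $q=1$ and $Z=P$, and denote the tuple of new shifts by $y$. Since $D-1-k\ge E-1$, the phase becomes linear in $x$. Its coefficient vector is
\[
\alpha M_D(h,y)+\zeta(y),
\]
where $\zeta(y)$ is independent of $h$. Lemma~\ref{lin}(i), followed by Lemma~\ref{lin}(ii) in the variable $h_1$, gives
\[
\Sigma_k^{2^{D-1-k}}\ll\nu(\alpha;P,\dots,P).
\]
Take $Y=Q^{1/(r(D-1))}\le P$ and $d=D$ in Lemma~\ref{dio}. Since $\alpha\notin\fN(Q)$, the right-hand side is $O(Y^{-(n-B)})$. Together with \eqref{first} this proves the lemma.
\end{proof}

By \eqref{cond2} we have
\[
\delta_0=\min(1,\ \omega-2\lambda-r-1)>0 .
\]
For $Q\ge P^{1/2}$ the bound of Lemma~\ref{minor} is $O(Q^{-r-1-\delta_0})$. By Dirichlet's theorem $\fN(P^{r(D-1)})$ is the whole torus. A dyadic decomposition and \eqref{meas} therefore give
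\begin{equation}\label{minorint}
\int_{\alpha\notin\fN(P^{1/2})}|T(\alpha)|\,d\alpha\ll P^{-rD-\delta_0/2}.
\end{equation}

\section{Major arcs. Proof of Theorem 2}\label{s8}

Let $\alpha\in\fN(Q)$ and $1\le Q\le X\le P$. Put $Y=(X/Q)^{1/\cE}$. If $|S(\alpha,\beta)|\ge CY^{-(n-B)/2^{E-1}}$, we can apply case (a) of the Main Lemma to each degree of $G$ in turn, because $\sum(e_i-1)\le\cE-1$. We conclude that $(\alpha,\beta)\in\fM(X)$. In view of \eqref{cond3}, this means that
\begin{equation}\label{off}
S(\alpha,\beta)\ll(X/Q)^{-4(\cE+r+2)}\qquad\text{for }(\alpha,\beta)\notin\fM(X).
\end{equation}
Let $H_0$ be the height of $(a,\theta)$, and let $H\ge H_0$ be that of $((a,b),(\theta,\phi))$. We take $Q=H_0$, $X=H/2$ and let $P\to\infty$, as in the proof of \eqref{decay}. This gives
\begin{equation}\label{decay2}
S_{a,b}I(\theta,\phi)\ll(H/H_0)^{-4(\cE+r+2)},
\end{equation}
the case $H<2H_0$ being trivial. In particular
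\[
A(a)=\sum_bS_{a,b},\qquad J(\theta)=\int I(\theta,\phi)\,d\phi
\]
converge absolutely.

\begin{Lem}\label{major}
If $P$ is large, $\alpha=a+\theta P^{-D}$ and $H_0\le P^{1/2}$, then
\[
T(\alpha)=A(a)J(\theta)+O(P^{-(r+2)/2}).
\]
\end{Lem}

\begin{proof}
Take $Q=P^{1/2}$ and $X=P^{3/4}$ in \eqref{off}. The $\beta$ with $(\alpha,\beta)\notin\fM(P^{3/4})$ contribute $O(P^{-r-2})$ to \eqref{T}.

For the other $\beta$, the uniqueness in \eqref{rep} shows that the representation of $(\alpha,\beta)$ extends the given one of $\alpha$. By Lemma~\ref{poisson} they contribute
\[
\sum_b\int_{H\le P^{3/4}}S_{a,b}I(\theta,\phi)\,d\phi+O(P^{-r-2}).
\]
If $H>P^{3/4}$, then $H/H_0\ge H^{1/3}$. As $\cE\ge s+1$, the bound \eqref{decay2} is then $O(H^{-(s+1)-(r+2)})$. Also $H$ is at least the height of $(b,\phi)$. By \eqref{meas} for the system $G$, we can thus drop the restriction on $H$ with an error $O(P^{-3(r+2)/4})$.
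\end{proof}

For large $H_0$ we now compare Lemmas \ref{minor} and \ref{major} at the special value $P=H_0^2$. At this value $\alpha\notin\fN(H_0/2)$, and so
\begin{equation}\label{AJ}
A(a)J(\theta)\ll H_0^{2\lambda-\omega}+H_0^{-r-2}\ll H_0^{-r-1-\delta_0}.
\end{equation}
For bounded $H_0$ the same estimate follows from \eqref{decay2}.

We return to a general $P$. Lemma~\ref{major}, \eqref{meas} and \eqref{AJ} give
\[
\int_{\fN(P^{1/2})}T(\alpha)\,d\alpha
=P^{-rD}\Bigl(\sum_a\int A(a)J(\theta)\,d\theta+O(P^{-\delta_0/2})\Bigr).
\]
With \eqref{minorint} this is \eqref{HL}, provided that $\fS=\sum_aA(a)$ and $\fJ=\int J(\theta)\,d\theta$ converge separately.

The system $G$ is locally soluble, and by \eqref{cond3} it satisfies \eqref{cond1}. Its singular series and integral are $A(0)$ and $J(0)$. Hence $A(0)>0$, and $J(0)>0$ for a suitable weight. Putting $a=0$, and then $\theta=0$, in \eqref{AJ}, we see that $\fJ$ and $\fS$ converge absolutely.

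It remains to prove positivity. By the Chinese remainder theorem $A(a)/A(0)$ is multiplicative. So $\fS$ is the absolutely convergent product of the local densities
\[
\sigma_p=\lim_{i\to\infty}\lim_{j\to\infty}p^{ir+js}
\operatorname{vol}\{x\in\Z_p^n:\ p^i\mid F(x),\ p^j\mid G(x)\}.
\]
Similarly, if $\gamma_\varepsilon$ denotes the Gaussian probability density of width $\varepsilon$, then Fourier inversion and dominated convergence give
\[
\fJ=\lim_{\varepsilon\to0}\lim_{\varepsilon'\to0}
\int w(u)\,\gamma_\varepsilon(F(u))\,\gamma_{\varepsilon'}(G(u))\,du .
\]
Near a non-singular zero, real or $p$-adic, the functions $F_i$ and $G_i$ are part of a coordinate system. A small neighbourhood of the zero therefore makes a positive contribution to the corresponding limit; in the real case we use that $w$ is positive there. The remaining contribution is non-negative. This completes the proof of Theorem~\ref{t2}.

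\section{Conclusion}

We finish by deducing the corollaries.

Browning and Heath-Brown \cite[\S3]{BH} show that a non-singular system can be replaced by an integral system which has the same degrees, generates the same ideal over $\Q$, and has $B\le R-1$. Corollary~\ref{c1} follows on applying Theorem~\ref{t1} to the new system.

For Corollary~\ref{c2} take $r=1$, $E=2$ and $k=D-2$ in Theorem~\ref{t2}. Then
\[
\lambda=2^{2-D}s(D^2-3D+4),\qquad m=s\binom{D-3}2 .
\]
The right-hand side of \eqref{cond2} equals
\[
(D-1)\bigl(2^D+4s(D^2-3D+4)\bigr)\le(D-1)2^D+4sD^3 .
\]
That of \eqref{cond3} is $\max\bigl(4m(m+1),16s(2s+3)\bigr)\le s^2D^4$.

For Corollary~\ref{c3} we may suppose, by Theorem~\ref{t1}, that $s\ge1$. Take $k=\lfloor2D/5\rfloor$. Since $k/2-E\ge D/30-1/2$, Hoeffding's bound for the binomial distribution gives
\[
\lambda\le sE\exp\bigl(-2(k/2-E)^2/k\bigr)\le D\,2^{D/200}e^{-D/180}\le2^{-D/400}
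\]
for large $D$. As $r+1+2\lambda\le(1+\lambda)(r+1)$, condition \eqref{cond2} holds. Finally $m\le s2^k$, so the right-hand side of \eqref{cond3} is at most an absolute constant times
\[
rD^2\,2^{(1/6+4/5+1/100)D}.
\]
The coefficient of $D$ in the exponent is less than $1$. Hence \eqref{cond3} also holds for large $D$.

\end{document}
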